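\documentclass[11pt, a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\Delta}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hh}{\mathcal{H}}

\title{Sharp uniqueness and concentration for the $Q$-curvature mean field equation on spheres of dimension $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $P_n$ be the conformally covariant operator of order $n$ on $\Sp^n$, which is non-local when $n$ is odd. For every $n\ge3$ and $\alpha>0$ we prove that the equation
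$$\alpha P_nu+(n-1)!\Big(1-\frac{e^{nu}}{\int_{\Sp^n}e^{nu}\,d\omega}\Big)=0$$
has a non-constant solution if and only if $\alpha=1$ or $\alpha<\frac12$. No symmetry or stability is assumed. This extends to all higher dimensions the uniqueness theorem of Gui and Moradifam on $\Sp^2$, and it implies the sharp Beckner inequality with vanishing center of mass recently obtained by Gui, Li, Wei and Ye. As $\alpha\uparrow\frac12$, all non-constant solutions concentrate at two antipodal points. The main tool is a comparison principle for the one-dimensional marginals of the volume measure, which gives explicit pointwise bounds up to the second concentration level.
\end{abstract}

\section{Introduction}

Let $\Sp^n\subset\R^{n+1}$ be the unit sphere, $g_0$ its round metric and $\omega$ its uniform probability measure. The $Q$-curvature of a conformal metric $e^{2u}g_0$ is the function $Q$ determined by
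\begin{equation}\label{eqQ}
P_nu+(n-1)!=Qe^{nu},
\end{equation}
where $P_n$ multiplies the spherical harmonics of degree $j$ by $j(j+1)\cdots(j+n-1)$. Thus $P_2=-\D$, and $P_4$ is the Paneitz operator. In odd dimension $P_n$ is non-local. For instance $P_3=(-\D)(1-\D)^{1/2}$ is the operator associated with the fractional $Q$-curvature of order three.

Much of our knowledge of equations like \eqref{eqQ} comes from blow-up analysis. In Euclidean domains this was initiated by Br\'ezis and Merle \cite{BM} for $n=2$. It was extended by Adimurthi, Robert and Struwe \cite{ARS} to $n=4$, and by DelaTorre, Gonz\'alez, Hyder and Martinazzi \cite{DGHM} to the non-local case $n=3$. On a closed manifold whose critical operator annihilates only the constants, and for positive prescribed curvature, compactness can be lost only when the total curvature is an integer multiple of
$$\Lambda_1:=(n-1)!\,|\Sp^n|,$$
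see \cite{DR,Mal,Ndi}. Such results are proved by contradiction, and they do not tell us what the solutions between two concentration levels are.

The basic model for this question is the mean field equation
\begin{equation}\label{eqmain}
\alpha P_nu+(n-1)!\left(1-\frac{e^{nu}}{\int_{\Sp^n}e^{nu}\,d\omega}\right)=0\quad\text{on }\Sp^n,\qquad \alpha>0.
\end{equation}
If we normalize $\int e^{nu}d\omega=1$ and use stereographic coordinates, then $U=u+\frac1\alpha\log\frac{2}{1+|x|^2}$ solves the prescribed curvature equation
$$(-\D)^{\frac n2}U=Q_\alpha e^{nU}\quad\text{in }\R^n,\qquad Q_\alpha(x)=\frac{(n-1)!}{\alpha}\left(\frac{1+|x|^2}{2}\right)^{\frac n\alpha-n},$$
with total curvature $\Lambda_1/\alpha$. The first two concentration levels are therefore $\alpha=1$ and $\alpha=\frac12$. For $\alpha=1$ the solutions are, up to additive constants, the logarithms of the conformal factors of the M\"obius transformations \cite{CY97}.

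The range $\frac12\le\alpha<1$ arose in the work of Chang and Yang on the Nirenberg problem \cite{CY87}. Equation \eqref{eqmain} is the Euler--Lagrange equation of the inequality
\begin{equation}\label{ineq}
\log\int_{\Sp^n}e^{n(u-\bar u)}\,d\omega\le\frac{\alpha\, n}{2(n-1)!}\int_{\Sp^n}uP_nu\,d\omega,\qquad \bar u:=\int_{\Sp^n}u\,d\omega .
\end{equation}
For $\alpha=1$ this holds for all $u\in H^{n/2}(\Sp^n)$ and is due to Beckner \cite{Beckner}. Under the constraint
\begin{equation}\label{center}
\int_{\Sp^n}x\,e^{nu}\,d\omega=0
\end{equation}
it holds for every $\alpha>\frac12$ up to an additive constant \cite{Aubin,CY95}. For $n=2$ Chang and Yang conjectured that no additive constant is needed. After partial results in \cite{GW,Lin,GL}, among others, Gui and Moradifam settled the conjecture by determining all the solutions of \eqref{eqmain}:

\begin{thm}[\cite{GM}]\label{thmGM}
If $n=2$ and $\frac12\le\alpha<1$, then every solution of \eqref{eqmain} is constant.
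\end{thm}

Their proof rests on the sphere covering inequality, hence on Bol's isoperimetric inequality and on nodal domains in the plane. For $n\ge3$, Wei and Xu \cite{WX} obtained \eqref{ineq} under \eqref{center} for $\alpha$ close to $1$. The analog of Theorem \ref{thmGM} has been studied mainly for axially symmetric solutions. Gui, Hu and Xie \cite{GHX4,GHXn} proved it for these solutions in part of the range when $n=4,6,8$, and the full range was reached in \cite{LWY} for $n=4$ and in \cite{GLWY6} for $n=6$. For axially symmetric functions in general dimension see \cite{GLWYax}. Very recently the inequality was established without symmetry:

\begin{thm}[\cite{GLWY}]\label{thmGLWY}
If $n\ge3$ and $\alpha\ge\frac12$, then \eqref{ineq} holds for every $u\in H^{n/2}(\Sp^n)$ satisfying \eqref{center}.
\end{thm}

Theorem \ref{thmGLWY} is a statement about minimizers, and it is deduced in \cite{GLWY} from a rigidity theorem for \emph{stable} critical points. As far as we know, the problem of determining all solutions of \eqref{eqmain} for $\frac12\le\alpha<1$ has remained open in every dimension $n\ge3$. Our main theorem solves it. By a solution we mean a weak solution in $H^{n/2}(\Sp^n)$.

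\begin{thm}\label{thm1}
Let $n\ge3$ and $\alpha\ge\frac12$. If $\alpha\neq1$, then every solution of \eqref{eqmain} is constant. If $\alpha=1$, then every solution satisfying \eqref{center} is constant.
\end{thm}

\begin{rem}
The point of the theorem is the range $\frac12\le\alpha<1$, where $Q_\alpha$ is increasing in $|x|$ and the method of moving planes does not apply. We include $\alpha\ge1$ only because the proof is the same.
\end{rem}

The restriction on $\alpha$ cannot be relaxed, and uniqueness is lost through concentration:

\begin{prop}\label{prop:existence}
Let $n\ge3$.
\begin{itemize}
\item[(i)] For every $\alpha\in(0,\frac12)$ equation \eqref{eqmain} has a non-constant solution.
\item[(ii)] Let $u_k$ be non-constant solutions with $\alpha=\alpha_k\to\frac12$ and $\int e^{nu_k}d\omega=1$. Then, up to a subsequence, there are points $\xi_k\to\xi$ in $\Sp^n$ such that $e^{nu_k}\omega\stackrel{*}{\rightharpoonup}\frac12(\delta_\xi+\delta_{-\xi})$ and
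$$\int_{\Sp^n}\big(1-(x\cdot\xi_k)^2\big)e^{nu_k}\,d\omega\le\left(\frac{2n}{n-2}+o(1)\right)(1-2\alpha_k).$$
\end{itemize}
\end{prop}

Hence, for $n\ge3$, \emph{equation \eqref{eqmain} has a non-constant solution if and only if $\alpha=1$ or $\alpha<\frac12$}. Non-constant solutions with $\frac1{n+1}<\alpha<\frac12$ were already found by bifurcation methods in \cite{GHX4,GHXn}, and our proof of (i) uses standard variational tools. We do not classify the solutions for $\alpha<\frac12$.

Theorem \ref{thm1} also gives Theorem \ref{thmGLWY}, in a form in which the first spherical harmonics do not contribute to the energy.

\begin{cor}\label{cor1}
Let $n\ge3$, let $u\in H^{n/2}(\Sp^n)$ satisfy \eqref{center}, and let $u^\perp$ be the projection of $u$ onto the spherical harmonics of degree at least $2$. Then
$$\log\int_{\Sp^n}e^{n(u-\bar u)}\,d\omega\le\frac{n}{4(n-1)!}\int_{\Sp^n}u^\perp P_nu^\perp\,d\omega,$$
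with equality only if $u$ is constant.
\end{cor}

Inequalities which omit the low modes were proved on the CR sphere in \cite{LS}. For related constrained versions of the logarithmic Hardy--Littlewood--Sobolev inequality see \cite{GKSV}.

\medskip

The main obstacle in proving Theorem \ref{thm1} is the lack of an explicit a priori bound. An estimate of Br\'ezis--Merle type, such as \cite[Lemma 3.1]{DGHM}, applies where the curvature has mass less than $\Lambda_1/2$, while here the total mass can be as large as $2\Lambda_1$. Moreover $P_n$ has no local maximum principle. We shall show that, whatever the order of $P_n$, the one-dimensional marginals of the volume measure satisfy a \emph{second order} differential inequality in suitable extremal directions, and we shall apply the maximum principle to that inequality.

To state the outcome, for real $d>0$ let $\nu_d$ be the probability measure on $[-1,1]$ with density proportional to $(1-t^2)^{\frac d2-1}$. When $d$ is an integer, this is the distribution of one coordinate on $\Sp^d$.

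\begin{prop}\label{prop:comparison}
Let $n\ge3$, $\alpha>0$, and let $u$ solve \eqref{eqmain} and \eqref{center}. Let $\mu$ be the probability measure proportional to $e^{nu}\omega$, and let $m$ be the largest eigenvalue of $\int x\otimes x\,d\mu$. If
$$0<d\le n-\frac n\alpha\,\frac{m}{1+m},$$
then for every $\xi\in\Sp^n$ and every convex $\vp\in C^2([-1,1])$
\begin{equation}\label{convexorder}
\int_{\Sp^n}\vp(x\cdot\xi)\,d\mu\le\int_{-1}^1\vp\,d\nu_d.
\end{equation}
If $\alpha\ge\frac12$, then one can take $d=n-2$, and
\begin{equation}\label{supbound}
u-\bar u\le\frac{2}{(n-1)(n-2)}.
\end{equation}
\end{prop}

In other words, up to the second concentration level the volume is no more concentrated, in any direction, than on a round sphere of dimension $n-2$. For $n\ge4$ the bound \eqref{supbound} and the spectral gap of $P_n$ give Theorem \ref{thm1}. For $n=3$ they do not suffice, and we repeat the comparison after subtracting a multiple of $\omega$ from $\mu$.

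Some ingredients of the proof are known. The symmetrization in Lemma \ref{lem:sym} is a familiar device for logarithmic interactions, see e.g.\ \cite{OS}. Testing \eqref{convexorder} with the functions $(t-\tau)_+$ goes back to \cite{HLP}. The integral representation and matrix eigenvalue estimates are also used in \cite{GLWY}, and we claim no novelty for the bound on $m$ in Lemma \ref{lem:moment}. The new step is the comparison principle, together with its refinement in dimension $3$.

\medskip

In Section \ref{section:representation} we rewrite \eqref{eqmain} in terms of the volume measure and derive the identities we need. Section \ref{section:proof} contains the proofs of Proposition \ref{prop:comparison} and Theorem \ref{thm1}. Proposition \ref{prop:existence} is proved in Section \ref{section:existence}, and Corollary \ref{cor1} in Section \ref{section:inequality}. A few classical facts are collected in the Appendix.

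\section{Representation formulas}\label{section:representation}

From now on $n\ge3$. Integrals are over $\Sp^n$ unless otherwise indicated, $\nabla$ and $\D$ refer to $g_0$, and $x_\xi:=x\cdot\xi$. Let $\Hh_j$ be the space of spherical harmonics of degree $j$. The operator $L:=P_n/(n-1)!$ vanishes on $\Hh_0$, and for $j\ge1$ it acts on $\Hh_j$ as multiplication by
$$\lambda_j=\frac{(j+n-1)!}{(j-1)!\,(n-1)!},\qquad\text{so that}\quad \lambda_1=n<\lambda_2=n(n+1)<\lambda_3<\cdots.$$
For a probability measure $\sigma$ on $\Sp^n$ and for $d>0$ we set
$$W_\sigma(x):=-\int\log(1-x\cdot y)\,d\sigma(y),\qquad c_d:=-\int_{-1}^1\log(1-t)\,d\nu_d(t).$$
If $\sigma=g\omega$ with $g\in L^2$, then by Lemma \ref{lem:green}
\begin{equation}\label{green}
LW_\sigma=g-1,\qquad \int W_\sigma\,d\omega=c_n .
\end{equation}

\begin{defn}
A probability measure $\sigma$ on $\Sp^n$ is \emph{regular} if $\sigma=g\omega$ with $0\le g\in C^\infty(\Sp^n)$, and \emph{centered} if $\int x\,d\sigma=0$. We denote by $m(\sigma)$ the largest eigenvalue of the matrix $M_\sigma:=\int x\otimes x\,d\sigma$.
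\end{defn}

If $\sigma$ is regular, then $M_\sigma$ is positive definite with trace one, hence $\frac1{n+1}\le m(\sigma)<1$. Since $\D x_\xi=-nx_\xi$ and $|\nabla x_\xi|^2=1-x_\xi^2$ for $\xi\in\Sp^n$, an integration by parts gives, for regular $\sigma=g\omega$ and $f\in C^1([-1,1])$,
\begin{equation}\label{parts}
\int f(x_\xi)\,\nabla x_\xi\cdot\nabla g\,d\omega=\int\big(nx_\xi f(x_\xi)-(1-x_\xi^2)f'(x_\xi)\big)\,d\sigma .
\end{equation}
We encode the marginals of $\sigma$ in the functions
$$h_\sigma(\xi,\tau):=\int(x_\xi-\tau)_+\,d\sigma,\qquad q_\sigma(\xi,\tau):=\int_{\{x_\xi>\tau\}}x_\xi\,d\sigma,\qquad(\xi,\tau)\in\Sp^n\times[-1,1].$$
Their derivatives in $\tau$ will be denoted by primes. The corresponding functions for $\nu_d$ are
$$h_d(\tau):=\int_{-1}^1(t-\tau)_+\,d\nu_d(t),\qquad q_d(\tau):=\int_\tau^1t\,d\nu_d(t),$$
and they satisfy (see Lemma \ref{lem:nu})
\begin{equation}\label{ode}
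q_d=h_d-\tau h_d',\qquad (1-\tau^2)h_d''=d\,q_d,\qquad h_d(-1)=1,\quad h_d(1)=0 .
\end{equation}

\begin{lem}\label{lem:h}
Let $\sigma=g\omega$ be regular and centered, and write $h=h_\sigma$, $q=q_\sigma$. Then
\begin{itemize}
\item[i)] $h$ is continuous, $h(\xi,\cdot)\in C^2((-1,1))$, $q=h-\tau h'$, $h(\xi,-1)=1$ and $h(\xi,1)=0$.
\item[ii)] $\displaystyle\int_{\{x_\xi>\tau\}}\nabla x_\xi\cdot\nabla g\,d\omega=nq(\xi,\tau)-(1-\tau^2)h''(\xi,\tau)$ for $|\tau|<1$.
\item[iii)] If $\xi$ is a maximum point of $h(\cdot,\tau)$, then $\displaystyle\int_{\{x_\xi>\tau\}}x\,d\sigma$ is a multiple of $\xi$.
\item[iv)] $\displaystyle W_\sigma(\xi)=\frac12-\log2+\int_{-1}^1\frac{h(\xi,\tau)}{(1-\tau)^2}\,d\tau$. The same formula gives $c_d$ if $h$ is replaced by $h_d$.
\end{itemize}
\end{lem}

\begin{proof}
The distribution of $x_\xi$ under $\sigma$ has a density which is continuous in $(-1,1)$. We have $h'=-\sigma(\{x_\xi>\tau\})$, so this density is $h''$, and $i)$ follows. To get $ii)$, apply \eqref{parts} to mollifications of the characteristic function $\chi_{(\tau,\infty)}$.

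Since $\sigma$ gives no mass to hyperplanes, the function $\xi\mapsto\int(x\cdot\xi-\tau)_+\,d\sigma$ is differentiable in $\R^{n+1}\setminus\{0\}$, and its gradient is the vector in $iii)$. At a maximum point on $\Sp^n$ this gradient is normal to the sphere.

Finally, Taylor's formula reads
\begin{equation}\label{taylor}
\vp(t)=\vp(-1)+\vp'(-1)(1+t)+\int_{-1}^1\vp''(\tau)(t-\tau)_+\,d\tau .
\end{equation}
Taking $\vp(t)=-\log(1-t)$ and using Tonelli's theorem we obtain $iv)$.
\end{proof}

For a regular measure $\sigma$, a point $\xi\in\Sp^n$ and a bounded Borel function $f$ on $[-1,1]$ define
$$\I_\sigma(f,\xi):=\int f(x_\xi)\,\nabla x_\xi\cdot\nabla W_\sigma\,d\sigma .$$

\begin{lem}\label{lem:sym}
We have
\begin{equation}\label{sym}
\I_\sigma(f,\xi)=\int x_\xi f(x_\xi)\,d\sigma-\frac12\iint\frac{(f(x_\xi)-f(y_\xi))(x_\xi-y_\xi)}{1-x\cdot y}\,d\sigma(x)d\sigma(y).
\end{equation}
Assume in addition that $\sigma$ is centered, that $f$ is non-decreasing, and that $\int f(x_\xi)\,x\,d\sigma$ is a multiple of $\xi$. Then $q:=\int x_\xi f(x_\xi)\,d\sigma$ is non-negative and
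\begin{equation}\label{key}
\I_\sigma(f,\xi)\le\frac{m(\sigma)}{1+m(\sigma)}\,q .
\end{equation}
\end{lem}

\begin{proof}
Since $\nabla x_\xi=\xi-x_\xi x$, differentiation under the integral sign yields
$$\nabla x_\xi\cdot\nabla W_\sigma(x)=\int\frac{y_\xi-x_\xi\,(x\cdot y)}{1-x\cdot y}\,d\sigma(y)=x_\xi-\int\frac{x_\xi-y_\xi}{1-x\cdot y}\,d\sigma(y).$$
As $1-x\cdot y=\frac12|x-y|^2$, the last integrand is bounded by $2/|x-y|$ in absolute value. We may therefore multiply by $f(x_\xi)$, integrate, and symmetrize in $x$ and $y$. This gives \eqref{sym}.

Under the additional assumptions the measure
$$d\Pi:=\tfrac12(f(x_\xi)-f(y_\xi))(x_\xi-y_\xi)\,d\sigma(x)d\sigma(y)$$
is non-negative. Its total mass is $q$, because $\sigma$ is centered. In particular $q\ge0$, and if $q=0$ both sides of \eqref{key} vanish. Using the centering again, together with $\int f(x_\xi)\,x\,d\sigma=q\xi$, we find
\begin{align*}
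\iint x\cdot y\,d\Pi&=\iint f(x_\xi)(x_\xi-y_\xi)\,(x\cdot y)\,d\sigma(x)d\sigma(y)\\
&=-\int f(x_\xi)\,x\cdot M_\sigma\xi\,d\sigma(x)=-q\,\xi\cdot M_\sigma\xi\ge-q\,m(\sigma).
\end{align*}
If $q>0$, the Cauchy--Schwarz inequality now gives
$$\iint\frac{d\Pi}{1-x\cdot y}\ge\frac{q^2}{\iint(1-x\cdot y)\,d\Pi}\ge\frac{q}{1+m(\sigma)},$$
and \eqref{key} follows from \eqref{sym}.
\end{proof}

We shall apply \eqref{key} in two situations. In the first one $f(t)=t$ and $\xi$ is an eigenvector of $M_\sigma$. In the second one $f=\chi_{(\tau,\infty)}$ and $\xi$ is a maximum point of $h_\sigma(\cdot,\tau)$.

\medskip

Let us return to the equation. By Beckner's inequality, a solution $u$ of \eqref{eqmain} satisfies $e^{nu}\in L^2$. Hence $u\in H^n(\Sp^n)\subset C^0(\Sp^n)$, and by iteration $u$ is smooth. Set
$$v:=n(u-\bar u),\qquad b:=\frac n\alpha,\qquad Z:=\int e^v\,d\omega,\qquad\rho:=\frac{e^v}{Z},\qquad\mu:=\rho\,\omega .$$
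Then $Z\ge1$ by Jensen's inequality, the condition $\alpha\ge\frac12$ becomes $b\le2n$, and \eqref{eqmain} becomes
\begin{equation}\label{eqv}
Lv=b(\rho-1),\qquad\int v\,d\omega=0 .
\end{equation}
From \eqref{green} we obtain
\begin{equation}\label{repr}
v=b(W_\mu-c_n),\qquad\nabla\rho=b\rho\,\nabla W_\mu .
\end{equation}
Together with \eqref{parts} this shows that for $f\in C^1([-1,1])$
\begin{equation}\label{poho}
\int\big(nx_\xi f(x_\xi)-(1-x_\xi^2)f'(x_\xi)\big)\,d\mu=b\,\I_\mu(f,\xi).
\end{equation}
For $f\equiv1$, \eqref{sym} and \eqref{poho} give the Kazdan--Warner identity $(b-n)\int x_\xi\,d\mu=0$ (compare \cite{KW}). Therefore
\begin{equation}\label{KW}
\mu\text{ is centered whenever }b\neq n .
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{section:proof}

Throughout this section $v$ is a solution of \eqref{eqv} whose measure $\mu$ is centered. By \eqref{KW}, it suffices to prove that $v\equiv0$ if $b\le2n$.

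\begin{lem}\label{lem:moment}
The number $m=m(\mu)$ satisfies
\begin{equation}\label{moment}
(1-m)\big((n-1)m-1\big)\le(b-2n)m^2 .
\end{equation}
In particular, $m\le\frac1{n-1}$ if $b\le2n$.
\end{lem}

\begin{proof}
Take $f(t)=t$ and a unit vector $\xi$ with $M_\mu\xi=m\xi$. By \eqref{poho} and \eqref{key},
$$(n+1)m-1\le\frac{b\,m^2}{1+m},$$
which is a rearrangement of \eqref{moment}. The last assertion follows since $m<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comparison}]
Write $h=h_\mu$ and $q=q_\mu$. We claim that
\begin{equation}\label{hhd}
h(\xi,\tau)\le h_d(\tau)\quad\text{on }\Sp^n\times[-1,1].
\end{equation}
If not, $h-h_d$ attains a positive maximum at some point $(\xi,\tau)$. Here $|\tau|<1$, because $h=h_d$ for $\tau=\pm1$. At this point $h'=h_d'$ and $h''\le h_d''$, so that
$$q-q_d=h-h_d>0,\qquad(1-\tau^2)h''\le d\,q_d .$$
On the other hand $\xi$ maximizes $h(\cdot,\tau)$. By Lemma \ref{lem:h} $iii)$ we can apply \eqref{key} with $f=\chi_{(\tau,\infty)}$. Using Lemma \ref{lem:h} $ii)$ and \eqref{repr} we get
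$$nq-(1-\tau^2)h''=b\,\I_\mu(f,\xi)\le\frac{b\,m}{1+m}\,q\le(n-d)q .$$
Hence $d\,q\le(1-\tau^2)h''\le d\,q_d$, a contradiction. This proves \eqref{hhd}, and \eqref{convexorder} follows from \eqref{taylor}.

If $b\le2n$, then $\frac m{1+m}\le\frac1n$ by Lemma \ref{lem:moment}, so we can take $d=n-2$. Lemma \ref{lem:h} $iv)$ and \eqref{hhd} give $W_\mu\le c_{n-2}$. By \eqref{repr} and Lemma \ref{lem:nu},
\begin{equation}\label{supv}
v\le b\,(c_{n-2}-c_n)\le\frac{2n}{(n-1)(n-2)},
\end{equation}
which is \eqref{supbound}.
\end{proof}

In the opposite direction, a non-trivial solution cannot have a small maximum. Consider the increasing function
$$E(s):=\frac{e^s-1}{s}=\int_0^1e^{rs}\,dr .$$

\begin{lem}\label{lem:gap}
If $v\not\equiv0$, then $E(\max v)\ge\dfrac{n(n+1)}{b}\,Z$.
\end{lem}

\begin{proof}
Since $\mu$ is centered, \eqref{eqv} shows that $v$ is orthogonal to $\Hh_0$ and $\Hh_1$. Therefore
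\[
n(n+1)\int v^2\,d\omega\le\int vLv\,d\omega=\frac bZ\int v(e^v-1)\,d\omega\le\frac bZ\,E(\max v)\int v^2\,d\omega .\qedhere
\]
\end{proof}

We can now prove Theorem \ref{thm1}. Assume by contradiction that $b\le2n$ and $v\not\equiv0$. Then Lemma \ref{lem:gap} gives
\begin{equation}\label{contr}
E(\max v)\ge\frac{n+1}{2}\,Z\ge\frac{n+1}{2}.
\end{equation}

\medskip

\textbf{Case 1:} $n\ge4$. By \eqref{supv} we have $v\le\frac43$. Since $e^{4/3}<4$, it follows that $E(\max v)<\frac94<\frac{n+1}2$, contradicting \eqref{contr}.

\medskip

\textbf{Case 2:} $n=3$. Now $b\le6$, and \eqref{supv} only gives $v\le3$. Set
$$\ve:=\min\Big\{\frac12,\ \min_{\Sp^3}\rho\Big\}\in\Big(0,\frac12\Big],\qquad\eta:=1-\ve,\qquad\rho=\ve+\eta g,\qquad\sigma:=g\,\omega .$$
The measure $\sigma$ is regular and centered. Since $W_\mu=\ve c_3+\eta W_\sigma$, \eqref{repr} becomes
\begin{equation}\label{repr3}
v=b\eta\,(W_\sigma-c_3),\qquad\nabla g=b(\eta g+\ve)\nabla W_\sigma .
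\end{equation}
Consequently, for every bounded Borel function $f$,
\begin{equation}\label{poho3}
\int f(x_\xi)\nabla x_\xi\cdot\nabla g\,d\omega=b\eta\,\I_\sigma(f,\xi)+b\ve\int f(x_\xi)\nabla x_\xi\cdot\nabla W_\sigma\,d\omega .
\end{equation}
For the rest of the proof we write $m=m(\sigma)$, $h=h_\sigma$ and $q=q_\sigma$.

\medskip

\emph{Step 1: the second moment.} We claim that
\begin{equation}\label{moment3}
m\le\frac1{2(1+\ve)},\qquad\text{that is,}\qquad\frac m{1+m}\le\frac1{3+2\ve}.
\end{equation}
Take $f(t)=t$ and a unit vector $\xi$ with $M_\sigma\xi=m\xi$. The function $x_\xi^2-\frac14$ lies in $\Hh_2$, where $-\D=8$ and $L=12$. By \eqref{green},
$$\int x_\xi\nabla x_\xi\cdot\nabla W_\sigma\,d\omega=4\int\Big(x_\xi^2-\frac14\Big)W_\sigma\,d\omega=\frac{4m-1}{12}\ge0 .$$
Thus \eqref{parts}, \eqref{key}, \eqref{poho3} and $b\le6$ give
$$4m-1\le\frac{6\eta\,m^2}{1+m}+\frac\ve2\,(4m-1).$$
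In terms of the concave function $F(y):=(4-y)(1+y)$ this reads $F(1/m)\le\frac{12\eta}{1+\eta}$. Since $\frac12\le\eta<1$, we have
$$F(1)=6>\frac{12\eta}{1+\eta},\qquad F(4-2\eta)-\frac{12\eta}{1+\eta}=\frac{2\eta(2\eta-1)(1-\eta)}{1+\eta}\ge0 .$$
By concavity $F>\frac{12\eta}{1+\eta}$ on $[1,4-2\eta)$. As $1/m>1$, we conclude that $1/m\ge4-2\eta=2(1+\ve)$, which is \eqref{moment3}.

\medskip

\emph{Step 2: the differential inequality.} Let $|\tau|<1$ and let $\xi$ be a maximum point of $h(\cdot,\tau)$. We claim that at $(\xi,\tau)$
\begin{equation}\label{diff3}
3q-(1-\tau^2)h''\le\theta q+6\ve\,(h-h_3),\qquad\text{where}\quad\theta:=\frac{6\eta}{3+2\ve}<2 .
\end{equation}
For fixed $y\in\Sp^3$ and $t=x\cdot y$, the function $-\log(1-t)$ belongs to $W^{2,1}(\Sp^3)$, and its Laplacian is
$$\frac{1-t^2}{(1-t)^2}-\frac{3t}{1-t}=1-t-\frac{t^2}{1-t}.$$
Since $\sigma$ is centered, it follows that
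$$-\D W_\sigma=\K g-1,\qquad\text{where}\quad\K g(x):=\int\frac{(x\cdot y)^2}{1-x\cdot y}\,g(y)\,d\omega(y).$$
The kernel of $\K$ is non-negative, and the same formula applied to $\omega$ shows that $\K1=1$. By the Funk--Hecke formula, integral operators whose kernels are integrable functions of $x\cdot y$ act as scalars on each $\Hh_j$, hence they commute. Applying this to $\K$ and to the operator with kernel $(x\cdot y-\tau)_+$, we obtain
\begin{align*}
\int_{\{x_\xi>\tau\}}\nabla x_\xi\cdot\nabla W_\sigma\,d\omega&=\int(x_\xi-\tau)_+(\K g-1)\,d\omega\\
&=\big(\K h(\cdot,\tau)\big)(\xi)-h_3(\tau)\le h(\xi,\tau)-h_3(\tau).
\end{align*}
The right-hand side is non-negative, because $h_3(\tau)$ is the average of $h(\cdot,\tau)$. Now \eqref{diff3} follows from \eqref{poho3} with $f=\chi_{(\tau,\infty)}$, using Lemma \ref{lem:h} $ii)$ and $iii)$, \eqref{key}, \eqref{moment3} and $b\le6$.

\medskip

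\emph{Step 3: the comparison.} By Lemma \ref{lem:nu},
$$h_1-h_3=\frac{q_3}2=\frac{(1-\tau^2)^{3/2}}{3\pi},\qquad 0<\frac{q_3}{q_1}\le\frac23\quad\text{in }(-1,1).$$
We claim that
\begin{equation}\label{kappa}
\kappa:=\sup_{\Sp^3\times(-1,1)}\frac{h-h_3}{h_1-h_3}\le\frac1{1+\ve}.
\end{equation}
We may assume that $\kappa>0$. Since $\sigma$ is centered,
$$h-h_3=\int(x_\xi-\tau)_+(g-1)\,d\omega=\int(\tau-x_\xi)_+(g-1)\,d\omega .$$
As $g$ is bounded, this gives $|h-h_3|\le C(1-\tau^2)^{5/2}$. Hence the quotient in \eqref{kappa} tends to zero uniformly as $|\tau|\to1$, and the supremum is attained at some point $(\xi,\tau)$. Then $\xi$ maximizes $h(\cdot,\tau)$, and the function $(1-\kappa)h_3+\kappa h_1$ touches $h(\xi,\cdot)$ from above at $\tau$. By \eqref{ode}, at this point
$$q=(1-\kappa)q_3+\kappa q_1,\qquad(1-\tau^2)h''\le3(1-\kappa)q_3+\kappa q_1,\qquad h-h_3=\frac\kappa2\,q_3 .$$
Inserting these relations into \eqref{diff3} and dividing by $q_1$, we get
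$$(2-\theta)\kappa\le\frac{q_3}{q_1}\big(\theta(1-\kappa)+3\ve\kappa\big).$$
The left-hand side is positive, so the inequality remains true with $\frac23$ in place of $q_3/q_1$. It then simplifies to $(6\eta-\theta)\kappa\le2\theta$. Since $6\eta=(3+2\ve)\theta$, this is \eqref{kappa}.

\medskip

\emph{Step 4: conclusion.} By \eqref{kappa}, Lemma \ref{lem:h} $iv)$ and Lemma \ref{lem:nu},
$$W_\sigma-c_3\le\frac{c_1-c_3}{1+\ve}=\frac1{2(1+\ve)}.$$
Moreover $W_\sigma\ge0$, because $-\log(1-t)\ge t$ and $\sigma$ is centered. Since $c_3=\log2-\frac12<\frac15$, \eqref{repr3} gives
\begin{equation}\label{twosided}
-\frac65\,\eta\le v\le3s,\qquad\text{where}\quad s:=\frac{1-\ve}{1+\ve}\in(0,1).
\end{equation}
If $\ve=\frac12$, then $v\le1$ and $E(\max v)\le e-1<2$, contradicting \eqref{contr}. Otherwise $\ve=\min\rho\ge e^{-6\eta/5}/Z$, and \eqref{contr} implies
\begin{equation}\label{last}
\log2\le\log E(3s)-\log Z\le\log E(3s)+\log\ve+\frac65\,\eta .
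\end{equation}
We bound the three terms on the right. Using $\sinh r\le re^{r^2/6}$ for $r\ge0$, and $2s^2\le s+s^3$,
$$\log E(3s)=\frac{3s}2+\log\frac{\sinh(3s/2)}{3s/2}\le\frac{3s}2+\frac{3s^2}8\le\frac{3s}2+\frac{s+s^3}5 .$$
Furthermore
$$\log\ve=\log\frac{1-s}{1+s}\le-2s-\frac{2s^3}3,\qquad\eta=\frac{2s}{1+s}\le\frac{2+8s}9,$$
the last inequality being equivalent to $(2s-1)^2\ge0$. Hence the right-hand side of \eqref{last} is at most $(8+23s-14s^3)/30$. The maximum of $23s-14s^3$ on $[0,1]$ is $\frac{46}3\sqrt{23/42}<12$. Thus \eqref{last} gives $\log2<\frac23$, which is false. This completes the proof of Theorem \ref{thm1}. \qed

\section{Proof of Proposition \ref{prop:existence}}\label{section:existence}

We need the following form of the quantization results in \cite{DR,Mal,Ndi}. We include a short proof, which combines the symmetrization argument of \cite{OS} with a Br\'ezis--Merle estimate as in \cite[Lemma 3.1]{DGHM}.

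\begin{lem}\label{lem:cc}
Let $v_k$ solve \eqref{eqv} with $b=b_k\to b_0>0$, and let $Z_k,\rho_k,\mu_k$ be the associated quantities. Up to a subsequence, one of the following holds:
\begin{itemize}
\item[(a)] $v_k$ converges in $C^0$ and in $H^{n/2}$ to a solution of \eqref{eqv} with $b=b_0$.
\item[(b)] $b_0=nN$ for an integer $N\ge1$, and $\mu_k\stackrel{*}{\rightharpoonup}\frac1N\sum_{\xi\in S}\delta_\xi$ for a set $S$ of $N$ points.
\end{itemize}
\end{lem}

\begin{proof}
Assume that $\mu_k\stackrel{*}{\rightharpoonup}\mu_\infty$, and let $S$ be the set of atoms of $\mu_\infty$. We first show that every $\xi\in S$ has mass $p=n/b_0$. Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$, and let $f_r(t):=\zeta((1-t)/r^2)$. The function $(1-x_\xi^2)f_r'(x_\xi)$ is bounded independently of $r$. It is supported in the closed annulus $A_r:=\{\sqrt2\,r\le|x-\xi|\le2r\}$, and $\mu_\infty(A_r)\to0$ as $r\to0$.

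The kernel of the double integral in \eqref{sym} is
$$T_r(x,y):=\frac{(f_r(x_\xi)-f_r(y_\xi))(x_\xi-y_\xi)}{|x-y|^2},\qquad T_r(x,x):=0 .$$
It vanishes unless $x$ or $y$ is within distance $2r$ of $\xi$. In that case
$$|x_\xi-y_\xi|\le\tfrac12|x-y|\,(4r+|x-y|),\qquad|f_r(x_\xi)-f_r(y_\xi)|\le\min\{1,C|x-y|/r\},$$
so $|T_r|\le C$ independently of $r$. Moreover $T_r$ is continuous outside $A_r\times A_r$. We can therefore let $k\to\infty$ in \eqref{poho} and \eqref{sym}, with an error of at most $C\mu_\infty(A_r)^2$. As $r\to0$, $T_r(x,y)$ tends to $\frac12$ if exactly one of $x,y$ equals $\xi$, and to $0$ otherwise. By dominated convergence $np=b_0(p-p(1-p))$, that is $p=n/b_0$. In particular $S$ is finite.

Next, every point outside $S$ is the center of a geodesic ball $B$ whose double $B'$ satisfies $b_k\mu_k(B')\le\frac12$ for large $k$. By \eqref{repr} and Jensen's inequality, for $x\in B$,
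$$e^{2v_k(x)}\le C\exp\Big(2b_k\int_{B'}\log\frac2{1-x\cdot y}\,d\mu_k(y)\Big)\le\frac C{\mu_k(B')}\int_{B'}\frac{2\,d\mu_k(y)}{1-x\cdot y}.$$
Since $n\ge3$, the right-hand side is bounded in $L^1(B)$. Thus $\rho_k\le e^{v_k}$ is bounded in $L^2(B)$, and \eqref{repr} shows that $v_k$ is locally uniformly bounded in $\Sp^n\setminus S$.

If $S=\emptyset$, then $v_k$ is bounded in $H^n$ by \eqref{eqv}, and (a) follows. If $\xi\in S$, then by lower semicontinuity
$$\liminf_{k\to\infty}v_k(x)\ge b_0(W_{\mu_\infty}(x)-c_n)\ge-n\log(1-x_\xi)-C .$$
As $(1-x_\xi)^{-n}$ is not integrable, Fatou's lemma gives $Z_k\to\infty$. Hence $\rho_k\to0$ locally uniformly outside $S$, so $\mu_\infty(S)=1$, and (b) holds.
\end{proof}

\begin{proof}[Proof of (ii)]
Here $b_k\to2n$. In case (a) of Lemma \ref{lem:cc}, Theorem \ref{thm1} would give $v_k\to0$ uniformly, contradicting Lemma \ref{lem:gap}. So (b) holds with $N=2$, and the two points are antipodal by \eqref{KW}. Consequently $m_k:=m(\mu_k)\to1$, and we can choose corresponding unit eigenvectors $\xi_k$ converging to one of the two points. By \eqref{moment},
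\[
1-m_k\le\frac{(b_k-2n)m_k^2}{(n-1)m_k-1}=\left(\frac{2n}{n-2}+o(1)\right)(1-2\alpha_k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (i)]
Fix $b_0>2n$. For a compact group $G\subset O(n+1)$, let $X_G$ be the space of $G$-invariant functions in $H^{n/2}(\Sp^n)$ with zero average, and set
$$\|v\|^2:=\int vLv\,d\omega,\qquad J_b(v):=\frac12\|v\|^2-b\log\int e^v\,d\omega .$$
Jensen's and Beckner's inequalities read
\begin{equation}\label{beckner}
0\le\log\int e^v\,d\omega\le\frac{\|v\|^2}{2n}.
\end{equation}
Together with Rellich's theorem, they show that if $v_k\rightharpoonup v$ weakly in $H^{n/2}$, then $e^{v_k}\to e^v$ in $L^p$ for all $p<\infty$. The functional $J_b$ is smooth and non-increasing in $b$, and its bounded Palais--Smale sequences are precompact. By $G$-invariance, its critical points in $X_G$ solve \eqref{eqv}.

We begin with a general observation. Suppose that
\begin{itemize}
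\item[(1)] $G$ has a finite orbit, and all its finite orbits have the same cardinality $\ell$;
\item[(2)] $b_0>n\ell$ and $b_0\notin n\ell\,\mathbb N$;
\item[(3)] $J_{b_0}\ge c>0$ on some sphere $\{\|v\|=r_0\}$ of $X_G$.
\end{itemize}
Then $J_{b_0}$ has a non-zero critical point. To see this, fix $b_1\in(n\ell,b_0)$. Let $\sigma=g\omega$ be the uniform probability measure on the union of the balls of small radius $r$ around the points of a finite orbit, and set $v_r:=b_1(W_\sigma-c_n)\in X_G$. By \eqref{green} and Jensen's inequality,
$$\|v_r\|^2=b_1\int v_r\,d\sigma,\qquad\log\int e^{v_r}d\omega\ge\int(v_r-\log g)\,d\sigma .$$
Moreover $\int\log g\,d\sigma\le n\log\frac1r+C$ and $\int v_r\,d\sigma\ge\frac{2b_1}\ell\log\frac1r-C$. Hence
$$J_{b_1}(v_r)\le b_1\Big(n-\frac{b_1}\ell\Big)\log\frac1r+C\to-\infty\quad\text{as }r\to0,$$
and in particular $\|v_r\|\to\infty$. Fix a small $r$. For every $b\in[b_1,b_0]$ the functional $J_b$ then has mountain pass geometry with endpoints $0$ and $v_r$, and its mountain pass level is at least $c$. Lemma \ref{lem:mono} provides $b_k\to b_0$ and critical points $v_k\in X_G$ with $J_{b_k}(v_k)\ge c$. In case (b) of Lemma \ref{lem:cc} the set $S$ would be a union of finite orbits, which is excluded by (1) and (2). Therefore a subsequence of $v_k$ converges to a solution $v$ with $J_{b_0}(v)\ge c$, as claimed.

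\medskip

\textbf{Case 1:} $2n<b_0<n(n+1)$. Take $G=O(n)\times O(1)$, so that $\ell=2$. The functions in $X_G$ are even, hence $\|v\|^2\ge n(n+1)\int v^2d\omega$. Thus the second variation of $J_{b_0}$ at $0$ is coercive, and (3) holds.

\medskip

\textbf{Case 2:} $n=3$ and $b_0=12$. Let $G=\mathbb Z_3\times O(2)$ act on $\R^2\times\R^2$, the first factor by rotations. Then (1) and (2) hold with $\ell=3$. Every $v\in X_G$ can be written as $v=sY+w$, where $Y=x_1^2+x_2^2-x_3^2-x_4^2\in\Hh_2$ and $w$ contains only harmonics of degree at least $3$. The function $Y$ is uniformly distributed on $[-1,1]$. In particular
$$\log\int e^{sY}d\omega=\log\frac{\sinh s}s=\frac{s^2}6-\frac{s^4}{180}+O(s^6),\qquad\Big\|Y^2-\frac13\Big\|_{L^2}^2=\frac4{45},$$
and one checks directly that $Y^2-\frac13\in\Hh_4$. Expanding as $\|v\|\to0$,
$$\frac{J_{12}(v)}{12}=\frac{s^4}{180}+\frac{\|w\|^2}{24}-\frac12\int w^2\,d\omega-\frac{s^2}2\int Y^2w\,d\omega+o(s^4+\|w\|^2).$$
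If $w_4$ is the component of $w$ in $\Hh_4$, then
$$\frac{s^2}2\int Y^2w\,d\omega\le\frac{s^2}{\sqrt{45}}\,\|w_4\|_{L^2}\le\frac{s^4}{270}+\frac32\|w_4\|_{L^2}^2 .$$
Since $\lambda_3=30$ and $\lambda_4=60$, we obtain $J_{12}(v)\ge c'(s^4+\|w\|^2)$ near $0$, with $c'>0$. This gives (3).

\medskip

\textbf{Case 3:} $b_0>n(n+1)$, or $b_0=n(n+1)$ and $n\ge4$. Take $G=O(2)\times O(n-1)$ and $Y=x_1^2+x_2^2-\frac2{n+1}\in\Hh_2$. Then
$$J_{b_0}(sY)=\frac{s^2}2\big(n(n+1)-b_0\big)\int Y^2d\omega-\frac{b_0s^3}6\int Y^3d\omega+O(s^4).$$
For $n\ge4$ we have $\int Y^3d\omega>0$, because $x_1^2+x_2^2$ has the beta distribution with parameters $1<\frac{n-1}2$. Hence $J_{b_0}$ takes negative values arbitrarily close to $0$.

The group $G$ has no finite orbits, and $G$-invariant measures are centered. By Theorem \ref{thm1} and Lemma \ref{lem:cc}, there is $R>0$ such that $\|v\|^2\le R$ for every solution $v\in X_G$ of \eqref{eqv} with $0<b\le b_0$. By \eqref{beckner} the functional $J_{b_0}(v)+(\|v\|^2-R)_+^2$ is coercive on $X_G$. It is also weakly lower semicontinuous, so it attains a negative minimum at some $v\neq0$. This function solves \eqref{eqv} with
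$$b=\frac{b_0}{1+4(\|v\|^2-R)_+}\le b_0 .$$
Therefore $\|v\|^2\le R$, and so $b=b_0$.
\end{proof}

\section{The sharp inequality}\label{section:inequality}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $X$ be the space of functions in $H^{n/2}(\Sp^n)$ orthogonal to $\Hh_0\oplus\Hh_1$, with the norm $\|\cdot\|$ of Section \ref{section:existence}. For $w\in X$ set
$$\Theta(w):=\min_{a\in\R^{n+1}}\log\int e^{w+a\cdot x}\,d\omega .$$
The function being minimized is coercive in $a$ and has positive definite Hessian. Its unique minimum point $a(w)$ depends smoothly on $w$, and is characterized by the condition $\int x\,e^{w+a\cdot x}d\omega=0$. If $u$ satisfies \eqref{center}, the left-hand side of the inequality in Corollary \ref{cor1} is therefore $\Theta(nu^\perp)$. So we have to prove that
\begin{equation}\label{theta}
\Theta(w)\le\frac{\|w\|^2}{4n},\qquad\text{with equality only for }w=0 .
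\end{equation}
Note that $a(0)=0$, so $w=0$ corresponds to constant functions $u$.

For $\delta\ge0$ consider
$$\Theta_\delta(w):=\Theta(w)-\frac{\|w\|^2}{4n}-\delta\|w\|^4 .$$
We claim that $0$ is its only critical point in $X$. Let $w$ be a critical point, let $a=a(w)$, and let $\mu=\rho\omega$ be the probability measure proportional to $e^{w+a\cdot x}\omega$. As $\rho-1$ is orthogonal to $\Hh_0\oplus\Hh_1$, the Euler--Lagrange equation is
$$Lw=b(\rho-1),\qquad\frac1b=\frac1{2n}+4\delta\|w\|^2 .$$
Thus $w$ is smooth and $\nabla\rho=\rho\,\big(b\nabla W_\mu+\nabla(a\cdot x)\big)$. As in \cite{CY87}, a Kazdan--Warner identity forces $a$ to vanish. Indeed, multiplying by $\nabla(a\cdot x)$ and using \eqref{parts} and \eqref{sym} with $f\equiv1$, we get
$$\int|\nabla(a\cdot x)|^2\,d\mu=(n-b)\int a\cdot x\,d\mu=0 .$$
Hence $a=0$, and $w$ solves \eqref{eqv} with $b\le2n$ and $\mu$ centered. By Theorem \ref{thm1}, $w=0$.

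The functional $\Theta$ is weakly upper semicontinuous, being an infimum of weakly sequentially continuous functionals, and $\Theta(w)\le\|w\|^2/(2n)$ by \eqref{beckner}. For $\delta>0$ the functional $\Theta_\delta$ therefore attains its maximum, which by the claim is $\Theta_\delta(0)=0$. Letting $\delta\to0$ we obtain the inequality in \eqref{theta}. If equality holds, then $w$ is a critical point of $\Theta_0$, hence $w=0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{The measures $\nu_d$ and the Green function}

If $t$ is distributed according to $\nu_d$, then $\frac{1+t}2$ and $\frac{1-t}2$ have the beta distribution with parameters $\frac d2,\frac d2$.

\begin{lem}\label{lem:nu}
The identities \eqref{ode} hold. Moreover
$$q_1=\frac{(1-\tau^2)^{1/2}}\pi,\qquad q_3=\frac{2(1-\tau^2)^{3/2}}{3\pi},\qquad h_1-h_3=\frac{q_3}2,$$
and
$$c_1=\log2,\qquad c_{n-2}-c_n=\frac1{(n-1)(n-2)}\quad\text{for }n\ge3 .$$
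\end{lem}

\begin{proof}
Write the density of $\nu_d$ as $h_d''(\tau)=d\,\gamma_d(1-\tau^2)^{\frac d2-1}$. Then $q_d=\gamma_d(1-\tau^2)^{d/2}$ and $h_d'=-\nu_d([\tau,1])$, which gives \eqref{ode}. We have $\gamma_1=\frac1\pi$ and $\gamma_3=\frac2{3\pi}$. The functions $h_1-h_3$ and $q_3/2$ vanish at $\pm1$, and both have second derivative $(2\tau^2-1)/(\pi\sqrt{1-\tau^2})$, so they coincide.

Finally, the logarithmic moment of the beta distribution gives $c_d=\psi(d)-\psi(\frac d2)-\log2$, where $\psi=\Gamma'/\Gamma$. The last two formulas follow from $\psi(1)-\psi(\frac12)=2\log2$ and $\psi(z+1)=\psi(z)+\frac1z$.
\end{proof}

The next lemma is well known, see \cite{Beckner}, and implies \eqref{green}.

\begin{lem}\label{lem:green}
The integral operator on $L^2(\Sp^n,\omega)$ with kernel $-\log(1-x\cdot y)$ acts on $\Hh_0$ as multiplication by $c_n$, and on $\Hh_j$, $j\ge1$, as multiplication by $1/\lambda_j$.
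\end{lem}

\begin{proof}
The first assertion is the definition of $c_n$. By the Funk--Hecke and Rodrigues formulas, the eigenvalue on $\Hh_j$ of the kernel $\vp(x\cdot y)$ is
$$\frac{\Gamma(\frac n2)}{2^j\,\Gamma(\frac n2+j)}\int_{-1}^1\vp^{(j)}(t)(1-t^2)^j\,d\nu_n(t).$$
For $\vp(t)=-\log(1-t)$ and $j\ge1$ this equals
\[
\frac{(j-1)!\,\Gamma(\frac n2)}{\Gamma(\frac n2+j)}\int_{-1}^1\Big(\frac{1+t}2\Big)^jd\nu_n(t)=\frac{(j-1)!\,(n-1)!}{(n+j-1)!}.\qedhere
\]
\end{proof}

\subsection{The monotonicity trick}

We used the following version of an argument due to Struwe.

\begin{lem}[{\cite[Theorem 1.1]{Jeanjean}}]\label{lem:mono}
Let $X$ be a Banach space, and let $\mathcal A,\mathcal B\in C^1(X)$ satisfy $\mathcal B\ge0$ and $\mathcal A(v)\to\infty$ as $\|v\|\to\infty$. Set $J_b=\mathcal A-b\mathcal B$ for $b$ in an interval $I\subset(0,\infty)$. Assume that there are $v_0,v_1\in X$ such that for every $b\in I$
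$$c(b):=\inf_\gamma\max_{t\in[0,1]}J_b(\gamma(t))>\max\{J_b(v_0),J_b(v_1)\},$$
the infimum being taken over the continuous paths from $v_0$ to $v_1$. Then, for almost every $b\in I$, the functional $J_b$ has a bounded Palais--Smale sequence at level $c(b)$.
\end{lem}

\end{document}
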